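\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Ex}{\mathsf{E}}
\renewcommand{\Pr}{\mathsf{P}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmI}{\mathrm{I}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\co}{\mathrm{c}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{Gowers-type bounds for squares and other patterns\\ in general position}
\author{Claude}
\date{Autonomous unpublished manuscript}
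\maketitle

\begin{abstract}
Let $F\subseteq\bbZ^2$ be a finite set with no three points on a line. We prove that a subset of $\{1,\ldots,N\}^2$ containing no homothetic copy of $F$ has density
\[O\big((\log\log N)^{-c}\big)\]
for some $c=c(F)>0$. In particular, axis-parallel squares obey a bound of the shape that Gowers obtained for arithmetic progressions and Shkredov obtained for corners. The same holds for every linear pattern in $\bbZ^d$ that satisfies a spanning condition on triples of its points.

The proof does not require an inverse theorem for the directional Gowers norms that control these patterns. It uses sampling and conditional entropy to reduce the problem to the inverse theorem for the classical Gowers norms. The reduction is made possible by giving each point of the pattern its own independent random system of coordinates.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

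\section{Introduction}

Let $k\geq 3$, let $\bfM=(M_1,\ldots,M_k)$ be a tuple of distinct homomorphisms $\bbZ^r\to\bbZ^d$, and write $[N]:=\{1,\ldots,N\}$. A \textbf{copy} of $\bfM$ is a set of $k$ distinct points of the form
\[a+M_1t,\ \ldots,\ a+M_kt,\qquad a\in\bbZ^d,\ t\in\bbN^r.\]
By the theorem of Furstenberg and Katznelson~\cite{FK}, a subset of $[N]^d$ of fixed positive density contains a copy of $\bfM$ once $N$ is large enough. Our subject is how large $N$ has to be.

We will say that $\bfM$ is in \textbf{general position} if
\begin{equation}\label{eq:gp}
(M_j-M_i)\bbZ^r+(M_j-M_l)\bbZ^r\quad\hbox{has finite index in }\bbZ^d
\end{equation}
whenever $i,j,l$ are distinct. For all such tuples we will show that a double exponential in a power of the inverse density is enough.

\subsection{Some concrete examples}

\begin{ex}\label{ex:planar}
If $r=1$ and $d=2$, then $\bfM$ is a finite set $F\subseteq\bbZ^2$, and its copies are the homothets $a+tF$ with $t\geq 1$. Condition~(\ref{eq:gp}) says that no three points of $F$ are collinear. The first examples are the corner $\{(0,0),(1,0),(0,1)\}$ and the square $\{0,1\}^2$. \fin
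\end{ex}

\begin{ex}
If $r=d$ and all the differences $M_i-M_j$ are non-singular, then~(\ref{eq:gp}) holds. This covers arithmetic progressions and non-singular matrix progressions of any length. More generally,~(\ref{eq:gp}) holds for a Zariski-generic tuple whenever $d\leq 2r$. \fin
\end{ex}

\begin{ex}\label{ex:non}
Condition~(\ref{eq:gp}) fails for the L-shape $\{(0,0),(0,1),(0,2),(1,0)\}$ and for the corner in $\bbZ^3$. Our results say nothing about these patterns. \fin
\end{ex}

\subsection{Density bounds}\label{subs:results}

\noindent\textbf{Theorem A}\quad\emph{Let $F\subseteq\bbZ^2$ be finite with no three points collinear. There are $C,c>0$ such that, for all $N\geq 3$, any $A\subseteq[N]^2$ containing no set $a+tF$ with $t\geq 1$ satisfies}
\[|A|\leq\frac{CN^2}{(\log\log N)^c}.\]

Applying this to a largest colour class gives the following.

\vspace{7pt}

\noindent\textbf{Corollary A$'$}\quad\emph{For $F$ as above there is a $C$ such that, if $m\geq 2$ and $N\geq\exp\exp(m^C)$, then every $m$-colouring of $[N]^2$ has a monochromatic homothet of $F$.}

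\vspace{7pt}

By Example~\ref{ex:planar}, Theorem A is a case of the next result. (If $|F|\leq 2$, first enlarge $F$.)

\vspace{7pt}

\noindent\textbf{Theorem B}\quad\emph{If $\bfM$ is in general position, then there is a $C=C(\bfM)$ with the following property. Whenever $0<\alpha\leq 1/2$ and $N\geq\exp\exp(\alpha^{-C})$, every $A\subseteq[N]^d$ with $|A|\geq\alpha N^d$ contains a copy of $\bfM$.}

\vspace{7pt}

Here is the idea of the proof. As in the hypergraph approach, we parametrize copies by $k$ variables $x_1,\ldots,x_k$, so that $t=x_1+\cdots+x_k$ and the $j^{\mathrm{th}}$ point does not depend on $x_j$. We compare two laws on the parameters: a law $\mu$ under which $t=0$, and a law $\nu$ under which $t$ is random. Under $\mu$ the $k$ points coincide, so they all lie in $A$ with probability $\gg\alpha$. We want a lower bound under $\nu$.

To get it, we repeatedly take one of the functions in play and replace it by a random prediction made from sampled values of that function. These sampled values depend on fewer variables. Suppose that, given its samples, the function is almost independent of
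\begin{itemize}
\item all the remaining functions under $\nu$, and
\item those remaining functions that are used by the same points of the pattern under $\mu$.
\end{itemize}
Then the replacement hardly changes the probability of success under $\nu$, and at worst it roughly squares that probability under $\mu$. After boundedly many replacements nothing depends on $x$, so the two probabilities agree.

The second kind of independence is the difficulty. For $k=4$ and any $\varphi:\bbZ\to\bbR/\bbZ$, the relation
\begin{equation}\label{eq:zero-sum}
\varphi(x_1)x_1+\varphi(x_1)x_2+\varphi(x_1)x_3+\varphi(x_1)x_4=0
\end{equation}
holds when $t=0$, and for a typical $\varphi$ it stays non-trivial on all long sub-grids. It is possible because several functions share the variable $x_1$. We prevent such sharing by using the redundancy in the parametrization. Let $K$ be the group of translations of $x$ that move no point of the pattern. We sample the $j^{\mathrm{th}}$ point in the coordinates $x-\kappa_j$, where $\kappa_1,\ldots,\kappa_k\in K$ are further variables. Under~(\ref{eq:gp}), the replacements can then be ordered so that every failure of independence is explained by more samples together with nilsequences.

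The nilsequences are removed by passing to a sub-grid. There are exponentially many of them, but each such passage makes polynomial progress in entropy. This is why only two exponentials appear.

\subsection{Relation to inverse problems for Gowers norms}

Gowers~\cite{Gow01} proved Theorem B for arithmetic progressions. That case has since been improved by Leng, Sah and Sawhney~\cite{LSS2}, and a quasipolynomial bound appears in~\cite{OAI}. For corners, Theorem A is due to Shkredov~\cite{Shk}, and a quasipolynomial bound to Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS}. Prendiville~\cite{Pre} treated non-singular matrix progressions of length four, which include squares of arbitrary orientation. Peluse~\cite{Pel} obtained bounds for L-shapes in $\bbF_p^n\times\bbF_p^n$. For axis-parallel squares in $[N]^2$, the bounds that we know of come from general tools such as hypergraph regularity~\cite{Sol,Gow07,NRS}, and are not towers of bounded height.

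Squares are controlled by a directional Gowers norm along three dependent directions. Austin~\cite{Aus} pointed to this norm as the first open case of the inverse problem that obstructs a higher-dimensional version of Gowers' argument, and he described the functions of maximal norm for all tuples of directions. Relation~(\ref{eq:zero-sum}) is one of the zero-sum tuples studied there. An inverse theorem for the three-direction norm over $\bbF_p^n$ has recently been proved by Astra~\cite{Ast}. Ziegler~\cite{Zie} develops an ergodic approach to it, and an earlier ergodic structure theorem is in~\cite{Aus2}. We neither use nor prove an inverse theorem for dependent directions. Our one deep input is the quasipolynomial inverse theorem for the classical norms~\cite{LSS1}.

Several other ideas are borrowed. Passing to a cover in which directions become independent is familiar from hypergraph regularity and from Host's extensions~\cite{Hos}. The comparison of $\mu$ and $\nu$ through local predictions is close to Lim's formulation~\cite{Lim} of the removal argument. Regularization by entropy appears in Tao~\cite{Tao}, and regularization by sampling in Ishigami~\cite{Ish}. Lemma~\ref{lem:elim} is a variant of the pinning argument of~\cite{Mon,RT}. Theorem~\ref{thm:inverse} is an entropy analog of inverse theorems of Mili\'cevi\'c~\cite{Mil} and Leng~\cite{Len2}, which concern independent directions together with copies of the whole group. The squaring step is related to Chu's inequality~\cite{Chu}. Making many nilsequences constant at once follows~\cite{GT09,LSS2}.

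\subsection{Outline of the paper}

Sections~\ref{sec:ent} and~\ref{sec:nil} prepare what we need about entropy and nilsequences. Section~\ref{sec:inv} combines them into an inverse theorem for conditional entropy. Section~\ref{sec:sites} introduces the variables $\kappa_j$ and the order of the replacements; it is the only place where~(\ref{eq:gp}) is used. Section~\ref{sec:proof} proves Theorem B, and Section~\ref{sec:ques} poses two questions.

\section{Entropy and sampling}\label{sec:ent}

We write $\rmH$ and $\rmI$ for Shannon entropy and mutual information in base $2$, and $\tv(X,X')$ for the total variation distance between the laws of $X$ and $X'$. Entropies are taken only of random variables with finitely many values. A \textbf{bit} on a set is a $\{0,1\}$-valued function, and a \textbf{label} is a finite, possibly empty, tuple of bits.

Suppose that $\tilde X$ is drawn from the conditional law of $X$ given $Y$, using fresh randomness. Then Pinsker's inequality gives
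\begin{equation}\label{eq:pinsker}
\tv\big((X,Y,Z),(\tilde X,Y,Z)\big)\leq\sqrt{\rmI(X;Z\,|\,Y)}.
\end{equation}

\begin{lem}\label{lem:cty}
If $X$ and $X'$ take values in $\{0,1\}^b$, where $b\geq1$, and $\tv((X,W),(X',W'))\leq\eps\leq 1$, then $|\rmH(X\,|\,W)-\rmH(X'\,|\,W')|\leq 3b\sqrt\eps$.
\end{lem}

\begin{proof}
Couple the two pairs so that they agree outside an event of probability at most $\eps$. Conditioning also on the indicator of that event lowers each entropy by an amount between $0$ and $2\sqrt\eps$. The two resulting entropies differ by at most $b\eps$.
\end{proof}

\begin{dfn}[Sampled label]\label{dfn:sample}
Let $X$ be a label on $V=V_1\times\cdots\times V_u$, and let $S=(s_1,\ldots,s_m)$ be a list of points of $V$. For $p\in V$ and $\omega\in\{0,\ldots,m\}^u$, let $p^\omega$ be the point whose $a^{\mathrm{th}}$ coordinate is that of $p$ if $\omega_a=0$, and that of $s_{\omega_a}$ otherwise. The \textbf{sampled label} is
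\[X_S(p):=\big(X(p^\omega)\big)_{\omega\neq 0}.\]
\end{dfn}

Every bit of $X_S$ ignores at least one of the factors $V_a$. If $SS'$ is the concatenation of two lists, then
\begin{equation}\label{eq:concat}
X_{SS'}(p)\quad\hbox{determines}\quad X_S(p)\ \hbox{ and }\ (X,X_S)_{S'}(p).
\end{equation}

The next lemma shows that resampled copies of $X$ predict it almost as well as any labels of small entropy that each ignore a variable. The number of copies does not depend on the sizes of $X$ and $Y$.

\begin{lem}\label{lem:elim}
Let $\xi_1,\ldots,\xi_e$ be independent, let $X,Y,Z_1,\ldots,Z_e$ be functions of them, and let $B\geq 2$ be an integer. Suppose that $Z_a$ does not depend on $\xi_a$ and that $\rmH(Z_a)\leq B$ for each $a$. Let $m:=B^{2^e}$, and let $\xi_{a,i}$ for $0\leq i\leq m$ be copies of $\xi_a$, all independent. For $\omega\in\{0,\ldots,m\}^e$, let a superscript $\omega$ denote evaluation at $(\xi_{a,\omega_a})_a$. Then
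\[\rmH\big(X^0\,\big|\,Y^0,(X^\omega,Y^\omega)_{\omega\neq 0}\big)\leq\rmH(X\,|\,Y,Z_1,\ldots,Z_e)+e/B.\]
\end{lem}

\begin{proof}
Put $m_a:=B^{2^a}$, so that $m_a=B^2m_1\cdots m_{a-1}$. Let $\Omega_a$ be the set of $\omega$ with $\omega_b<m_b$ for $b\leq a$ and $\omega_b=0$ for $b>a$, and let
\[h_a:=\rmH\big(X^0\,\big|\,Y^0,\ (X^\omega,Y^\omega)_{\omega\in\Omega_a\setminus 0},\ (Z_b^\omega)_{b>a,\,\omega\in\Omega_a}\big).\]
Then $h_0$ is the entropy on the right of the desired inequality, and $h_e$ is at least the entropy on the left. So it suffices to prove that $h_a\leq h_{a-1}+1/B$.

Write $h_{a-1}=\rmH(X^0\,|\,W,Z)$, where $Z:=(Z_a^\omega)_{\omega\in\Omega_{a-1}}$ and $W$ is the rest of the conditioning. We have $\rmH(Z)\leq m_a/B$. For $0\leq i<m_a$, let $(X_i,W_i)$ be obtained from $(X^0,W)$ by replacing $\xi_{a,0}$ with $\xi_{a,i}$. This replacement does not affect $Z$. By the chain rule,
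\[\sum_{i<m_a}\rmI\big(X_i,W_i;Z\,\big|\,(X_j,W_j)_{j<i}\big)\leq\rmH(Z),\]
so some $i$ satisfies $\rmI(X_i;Z\,|\,W_i,(X_j,W_j)_{j<i})\leq 1/B$. For this $i$,
\begin{align*}
h_{a-1}=\rmH(X_i\,|\,W_i,Z)&\geq\rmH\big(X_i\,\big|\,W_i,(X_j,W_j)_{j<i}\big)-1/B\\
&\geq\rmH\big(X_i\,\big|\,W_i,(X_j,W_j)_{j\neq i}\big)-1/B.
\end{align*}
By symmetry in the index $i$, the last entropy equals $h_a$.
\end{proof}

\section{Nilsequences}\label{sec:nil}

In this section, constants may depend on the degrees and on the number of variables.

\subsection{Quoted results}

We use the standard definitions of a filtered nilmanifold $G/\Gamma$ of degree $s$, its complexity and metric, and polynomial sequences in $G$: see~\cite{GT12,LSS1}.

\begin{thm}[Leng--Sah--Sawhney~\cite{LSS1}]\label{thm:LSS}
Let $s\geq 1$ and $0<\delta\leq 1/4$. Suppose that $f:[N]\to\mathbb{C}$ satisfies $|f|\leq 1$ and $\|f\|_{U^{s+1}[N]}\geq\delta$. Then, for some $\Delta\leq(\log(1/\delta))^{O_s(1)}$, one has
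\[\Big|\sum_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}\Big|\geq\exp(-\Delta)N.\]
Here $G/\Gamma$ has degree $s$, dimension at most $\Delta$ and complexity at most $\exp\Delta$; $g$ is a polynomial sequence; and $F$ is $1$-bounded and $(\exp\Delta)$-Lipschitz. \qed
\end{thm}

For $\Delta\geq2$, a \textbf{nilsequence of degree $s$ and size $\Delta$} on $\bbZ^n$ will mean a function $z\mapsto F(g(\lambda(z))\Gamma)$, where $G/\Gamma$, $g$ and $F$ obey the above bounds in terms of $\Delta$, $F$ is real, and $\lambda:\bbZ^n\to\bbZ$ is affine. This class is preserved by integer affine substitutions.

The Mal'cev coordinates $\co:G\to\bbR^{\dim G}$ identify $\Gamma$ with $\bbZ^{\dim G}$. They fall into $s$ layers, and the subgroup $G_i$ of the filtration is the set on which the first $i-1$ layers vanish. We need three standard facts, for which see~\cite[Appendix A]{GT12} and, for the dependence on the dimension,~\cite[Appendix B]{Len1}.
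\begin{itemize}
\item[(N1)] $\co(gh)$ is a polynomial of degree $O_s(1)$ in $\co(g)$ and $\co(h)$. The coordinates of a polynomial sequence are polynomials of degree $O_s(1)$.
\item[(N2)] If $h\in G_i$, then $\co(gh)$ agrees with $\co(g)+\co(h)$ in the first $i$ layers.
\item[(N3)] If $|\co(g)|_\infty,|\co(h)|_\infty\leq 2$, then the distance from $g\Gamma$ to $h\Gamma$ is at most $\exp(\Delta^{O_s(1)})|\co(g)-\co(h)|_\infty$.
\end{itemize}

We also use Schmidt's recurrence theorem~\cite{Sch}, in the form recorded in~\cite[Section 2]{LSS2}. For every $e\geq 1$ there is a $c_e>0$ such that any reals $\vartheta_1,\ldots,\vartheta_J$ satisfy
\begin{equation}\label{eq:schmidt}
\min_{1\leq q\leq L}\ \max_{j\leq J}\|q^e\vartheta_j\|_{\bbR/\bbZ}\ll_e JL^{-c_e/J^2}.
\end{equation}

\subsection{Packing by cubes}

A \textbf{cube} of \textbf{side} $L$ and \textbf{step} $q\in\bbN$ is a set $z_0+q[L]^n\subseteq\bbZ^n$. A \textbf{$\theta$-packing} of it is a family of disjoint cubes inside it, each of side at least $L^\theta$, which covers all but a fraction $L^{-\theta}$ of its points. If each cube of a $\theta$-packing is given a $\theta'$-packing, the result is a $(\theta\theta'/2)$-packing, provided $L^{\theta\theta'}\geq 4$.

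The next two results are multidimensional versions of results in~\cite[Section 2]{LSS2}.

\begin{lem}\label{lem:poly}
Given $e$ and $n$, there is a $C$ such that the following holds. Let $P_1,\ldots,P_J$ be real polynomials of degree at most $e$ on $\bbZ^n$, where $J\geq 2$. Let $\theta:=J^{-C}$ and $\log L\geq J^C$. Then $[L]^n$ has a $\theta$-packing such that, on each of its cubes, each $P_j$ is within $L^{-\theta}$ of a constant modulo $1$.
\end{lem}

\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. There are $O(J)$ coefficients of degree $e$. By~(\ref{eq:schmidt}), some $q\leq L^{1/2}$ satisfies $\|q^e\vartheta\|_{\bbR/\bbZ}\leq L^{-\gamma}$ for each such coefficient $\vartheta$, where $J^{-2}\ll\gamma\leq 1/2$. Pack $[L]^n$ with cubes of step $q$ and side $\lfloor L^{\gamma/2e}\rfloor$, leaving out a fraction $O(L^{-1/4})$. On each of these cubes, $w\mapsto P_j(z_0+qw)$ agrees modulo $1$ with a polynomial of degree less than $e$, up to an error $O(L^{-\gamma/2})$. Now apply the inductive hypothesis on each cube.
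\end{proof}

\begin{prop}\label{prop:pack}
Given $s$ and $n$, there is a $C$ such that the following holds. Let $\psi_1,\ldots,\psi_J$ be nilsequences of degree $s$ and size $J\geq 2$ on $\bbZ^n$. Let $\theta:=J^{-C}$ and $\log L\geq J^C$. Then $[L]^n$ has a $\theta$-packing such that each $\psi_j$ varies by at most $L^{-\theta}$ on each of its cubes.
\end{prop}

\begin{proof}
Call a quantity small if it is at most $L^{-1/J^{O(1)}}$. We refine the packing in $s$ rounds. After round $i$, each cube will carry representations $\psi_j(z)=F_j(g_j(z)\Gamma_j)$ with two properties: $\co\circ g_j$ is a polynomial of bounded degree, and each coordinate in its first $i$ layers is within a small distance of a constant in $[0,1]$. For $i=0$ this is (N1).

For round $i$, let $e=O(1)$ bound the current degrees. On each cube, apply Lemma~\ref{lem:poly} to the at most $J^2$ coordinates in the $i^{\mathrm{th}}$ layers. On each new cube, the $i^{\mathrm{th}}$ layer of $\co\circ g_j$ is the sum of a constant vector with entries in $[0,1]$, an integer vector $b_j(z)$, and a small error. Within that cube, all differences of $b_j$ of order $e+1$ are both integral and small, so they vanish. Hence $b_j$ agrees there with a polynomial of degree at most $e$.

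Multiply $g_j(z)$ on the right by the element of $\Gamma_j$ whose coordinates are $-b_j(z)$ in layer $i$ and zero elsewhere. This does not change $\psi_j$, and by (N1) and (N2) it completes the round.

After round $s$, the result follows from (N3) and the Lipschitz bound on $F_j$.
\end{proof}

\subsection{A regularity lemma}

Let $s\geq 2$, and let $f:\bbZ^v\to[-1,1]$ be supported in $[L]^v$. We call $f$ \textbf{$(s,\delta)$-uniform} if
\[\Big|\sum_{h_1,\ldots,h_s\in[L]^v}f(h_1+\cdots+h_s)\prod_{c=1}^sb_c(h_1,\ldots,h_s)\Big|\leq\delta L^{vs}\]
whenever each $b_c$ is $1$-bounded and does not depend on $h_c$.

Given $[-1,1]$-valued functions $\psi_1,\ldots,\psi_J$ and a random point $p$, their \textbf{random signs} are a vector $\Xi\in\{\pm1\}^J$ whose entries, conditionally on $p$, are independent with means $\psi_j(p)$.

\begin{lem}\label{lem:reg}
Let $X$ be a label on $[L]^v$, let $p$ be uniform on $[L]^v$, and let $0<\delta\leq 1/4$. For some $\Delta\leq(\log(1/\delta))^{O(1)}$, there are at most $\exp(O(\Delta))$ nilsequences of degree $s-1$ and size $\Delta$ with the following property. Let $\Xi$ be their random signs, and draw $\tilde X$ from the conditional law of $X(p)$ given $\Xi$, using fresh randomness. Then for every value $\xi$, the function
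\[f_\xi(p):=1_{\{X(p)=\xi\}}-\Pr(\tilde X=\xi\,|\,p),\]
extended by zero, is $(s,\delta)$-uniform.
\end{lem}

\begin{proof}
Start with no nilsequences, and suppose at some stage that $f_\xi$ is not uniform. The map $\lambda(h):=\sum_i(sL)^{i-1}h_i$ is injective on $[sL]^v$ and sends $[L]^v$ into $[N']$, where $N':=(sL)^v$. Transfer $f_\xi$ and the functions $b_c$ along $\lambda$, extending them by zero. The usual $s$ applications of the Cauchy--Schwarz inequality show that the transfer of $f_\xi$ has $U^s[N']$-norm $\gg\delta$. After taking a real or imaginary part, Theorem~\ref{thm:LSS} gives a nilsequence $\psi$ with $|\Ex f_\xi(p)\psi(p)|\geq\exp(-\Delta)/2$.

Add $\psi$ to the list, and let $\chi$ be its random sign. Since $\Ex(\chi\,|\,p,\Xi)=\psi(p)$, we have
\[\Ex f_\xi(p)\psi(p)=\Ex\big[\big(1_{\{X=\xi\}}-\Pr(X=\xi\,|\,\Xi)\big)\chi\big].\]
It follows that $\|\Pr(X=\xi\,|\,\Xi,\chi)-\Pr(X=\xi\,|\,\Xi)\|_2\geq\exp(-\Delta)/2$. So the energy $\sum_\xi\|\Pr(X=\xi\,|\,\Xi)\|_2^2$ increases by at least $\exp(-2\Delta)/4$. The energy is at most $1$, so the process stops within $4\exp(2\Delta)$ steps.
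\end{proof}

\section{An inverse theorem for conditional entropy}\label{sec:inv}

Fix finitely generated free Abelian groups $\Lambda_0\leq\Lambda$, an identification $\Lambda_0=\bbZ^n$, and a norm $|\cdot|$ on $\Lambda\otimes\bbR$. Fix also a homomorphism
\[\pi:\Lambda\to V=V_1\times\cdots\times V_u,\]
where $V_a=\bbZ^{v_a}$ and $v:=\sum_av_a\geq 1$. Labels on $V$ are regarded as labels on $\Lambda$ by composing with $\pi$. For a cube $Q\subseteq\Lambda_0$, we write $\rmH_Q$ for entropy under the uniform law on $Q$.

\begin{dfn}[Admissible family]
A family of subgroups $U_1,\ldots,U_u,U'_1,\ldots,U'_w\leq\Lambda$, where $w\geq0$, is \textbf{admissible} for $\pi$ if $\pi(U_a)\supseteq V_a$ for every $a$, and $\pi(U'_b)$ has finite index in $V$ for every $b$.
\end{dfn}

The next theorem concerns bits that are invariant under such subgroups. Whatever they reveal about a label on $V$ can also be learned by sampling that label and passing to smaller cubes.

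\begin{thm}\label{thm:inverse}
Given the above data and an admissible family, there is a positive integer $C$ for which the following holds. Let $2\leq B\leq D$ be integers, let $\log\log L\geq D^C$, and let $z$ be uniform on $[L]^n\subseteq\Lambda_0$. Let $y$ be a finitely supported random element of $\Lambda$ such that
\begin{itemize}
\item[(a)] $\tv(y+h,y)\leq|h|L^{-1/3}$ for all $h$ in the group generated by the family;
\item[(b)] $\tv(\pi y,\pi z)\leq L^{-1/3}$.
\end{itemize}
Let $X$ and $Y$ be labels on $V$ with at most $D$ bits each. Let $Z$ be a label on $\Lambda$ with at most $B$ bits, each of which is invariant under some member of the family.

Then there are an $\exp(-D^C)$-packing of $[L]^n$ and, for each of its cubes $Q$, a list $S_Q$ of at most $B^C$ points of $V$, such that
\[\sum_Q\frac{|Q|}{L^n}\,\rmH_Q\big(X\,\big|\,Y,(X,Y)_{S_Q}\big)\ \leq\ \rmH\big(X(\pi y)\,\big|\,Y(\pi y),Z(y)\big)+\frac1B.\]
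\end{thm}

\begin{proof}
We may assume that $w\geq 1$, by adjoining $U_1+\cdots+U_u$ to the family. Choose homomorphisms $\iota_a:V_a\to U_a$ such that $\pi\iota_a$ is the inclusion of $V_a$. Together they define a section $\iota:V\to\Lambda$ of $\pi$. Choose also $\ell\in\bbN$ and homomorphisms $\iota'_b:V\to U'_b$ such that each $\pi\iota'_b$ is multiplication by $\ell$. Put
\[m:=(2(u+w)B)^{2^{u+w}},\qquad D_1:=2(m+1)^{u+w}D,\qquad\eps:=2^{-C_1D_1},\]
\[L_1:=\lfloor L^{1/6}\rfloor,\qquad L_2:=\lfloor\eps L_1\rfloor,\qquad L_3:=\lfloor\eps L_2\rfloor.\]
We will change the underlying law five times, each time by $O(2^{D_1}m\eps)$ in total variation. If the constant $C_1$ is large enough, Lemma~\ref{lem:cty} shows that each change alters a conditional entropy of $X$ by at most $1/(10B)$. The only other loss will be $1/(2B)$, in Step 2.

A \textbf{box} will mean a set $p_0+[L_1]^v$ with $p_0\in L_1V$. The boxes partition $V$.

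\vspace{7pt}

\emph{Step 1: passing to a product space.}\quad Each element of $\Lambda$ is uniquely of the form $y_0+\iota(h)$ with $\pi y_0\in L_1V$ and $h\in[L_1]^v$. Decompose $y$ in this way, keep $y_0$, and replace $h$ by an independent uniform element $h=(h_1,\ldots,h_u)$ of $[L_1]^v$. This averages the law of $y$ over each set $y_0+\iota([L_1]^v)$. The change in the law is at most $2^v$ times the average of $\tv(y+\iota(h'),y)$ over $|h'|_\infty<L_1$, which is $O(L^{-1/6})$ by (a).

Let $g_1,\ldots,g_w$ be further independent variables, uniform on $[L_2]^v$. Using (a) again, $y$ is within $O(L^{-1/6})$ in law of
\[y_0+\sum_a\iota_a(h_a)+\sum_b\iota'_b(g_b).\]
Our first change of law is to replace $y$ by this element. We then condition on $y_0$, which can only lower $\rmH(X\,|\,Y,Z)$. Let $\Box$ be the box $\pi y_0+[L_1]^v$.

We record one consequence of (b) for later use: $\pi z$ is within $O(L^{-1/6})$ in law of a uniform point of the random box $\Box$.

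\vspace{7pt}

\emph{Step 2: eliminating $Z$.}\quad Fix $y_0$. Each bit of $Z$ ignores one of the independent variables $h_1,\ldots,h_u,g_1,\ldots,g_w$. Apply Lemma~\ref{lem:elim} with $2(u+w)B$ in place of $B$. At a cost of $1/(2B)$, it replaces $Z$ in the conditioning by an array of values of $(X,Y)$, formed from copies $h_{a,i}$ and $g_{b,i}$ with $0\leq i\leq m$.

To describe this array, put
\[s_i:=\pi y_0+(h_{1,i},\ldots,h_{u,i})+\ell\sum_bg_{b,0},\qquad p:=s_0,\qquad S:=(s_1,\ldots,s_m).\]
In the notation of Definition~\ref{dfn:sample}, its entries are
\begin{equation}\label{eq:array}
(X,Y)\Big(p^\omega+\ell\sum_b(g_{b,\omega'_b}-g_{b,0})\Big),\qquad\omega\in\{0,\ldots,m\}^u,\ \omega'\in\{0,\ldots,m\}^w.
\end{equation}
They have at most $D_1$ bits in total. Since $L_2\leq\eps L_1$, a second change of law, of size $O(m\eps)$, makes $s_0,\ldots,s_m$ uniform on $\Box$ and independent of each other and of $g:=(g_{b,i})_{b,i}$.

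Let $Y^+:=(Y,(X,Y)_S)$. The entries with $\omega'=0$ make up $\bfX(p):=(X(p),Y^+(p))$. Let $W(p,g)$ consist of the entries with $\omega'\neq 0$. The entropy that we must now bound from below is
\begin{equation}\label{eq:after-elim}
\rmH\big(X(p)\,\big|\,Y^+(p),W(p,g)\big).
\end{equation}
It depends on $y_0$ only through $\Box$. Conditioning on $S$ does not increase it, so for each box we may fix a value $S=S_\Box$ for which it is no larger.

\vspace{7pt}

\emph{Step 3: replacing $W$ by nilsequences.}\quad Fix $\Box$ and $S_\Box$. Divide the entries of $W$ into $s:=w2^u$ classes $W_c$, indexed by pairs $c=(b,I)$ with $b\in[w]$ and $I\subseteq[u]$. The entry~(\ref{eq:array}) belongs to the class $(b,I)$ if $b$ is the least index with $\omega'_b\neq 0$ and $I=\{a:\omega_a=0\}$.

For $e\in V$, let $e_I$ be its projection to the factors indexed by $I$. Let $\tau_c(e)$ be the translation of $(p,g)$ given by
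\[p\mapsto p+\ell e,\qquad g_{b,i}\mapsto g_{b,i}-e_I\quad(1\leq i\leq m),\]
with all other variables fixed. For an entry in the class $c$, this adds $\ell e_I$ to $p^\omega$ and subtracts $\ell e_I$ from the sum in~(\ref{eq:array}). So $W_c$ is invariant under $\tau_c(e)$.

Apply Lemma~\ref{lem:reg} to $\bfX$ on $\Box$, with this $s$ and with $\delta:=\eps^{2vs+1}$. It produces random signs $\Xi$, a variable $\tilde\bfX=(\tilde X,\tilde Y^+)$, and uniform functions $f_\xi$. We generate $\Xi$ and $\tilde\bfX$ from $p$, independently of $g$. For any values $\xi$ and $\zeta=(\zeta_c)_c$,
\[\Pr(\bfX=\xi,W=\zeta)-\Pr(\tilde\bfX=\xi,W=\zeta)=\Ex\Big[f_\xi(p)\prod_c1_{\{W_c(p,g)=\zeta_c\}}\Big].\]
Translate $(p,g)$ by $\sum_c\tau_c(e_c)$, where the $e_c$ are independent and uniform on $[L_3]^v$. This changes the expectation by $O(m\eps)$. For fixed $(p,g)$, the average over the $e_c$ has the form
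\[L_3^{-vs}\sum_{(e_c)_c}f_\xi\Big(p+\ell\sum_ce_c\Big)\prod_cb_c,\]
where $b_c$ is $1$-bounded and does not depend on $e_c$. Take the vectors $\ell e_c$ as new variables, adding $p-\pi y_0$ to one of them. Since $s\geq 2$, the constraint on the range of each new variable can be absorbed into a factor $b_{c'}$ belonging to another class. So uniformity bounds this average by $\delta(L_1/L_3)^{vs}=O(\eps)$.

Summing over $(\xi,\zeta)$ gives $\tv((\bfX,W),(\tilde\bfX,W))=O(2^{D_1}m\eps)$. This is the third change of law. It turns~(\ref{eq:after-elim}) into
\[\rmH(\tilde X\,|\,\tilde Y^+,W)\geq\rmH(\tilde X\,|\,\tilde Y^+,W,\Xi)=\rmH\big(X(p)\,\big|\,Y^+(p),\Xi\big).\]
The equality holds because $\tilde\bfX$ is independent of $W$ given $\Xi$, and $(\tilde\bfX,\Xi)$ has the same law as $(\bfX,\Xi)$.

\vspace{7pt}

\emph{Step 4: passing to cubes.}\quad Average over the boxes. As the fourth change of law, replace $p$ by $\pi z$, so that $\Box$ is now the box containing $\pi z$. We have shown that
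\begin{equation}\label{eq:almost}
\rmH\big(X(\pi z)\,\big|\,Y^+(\pi z),\Xi,\Box\big)\leq\rmH\big(X(\pi y)\,\big|\,Y(\pi y),Z(y)\big)+\frac{9}{10B}.
\end{equation}

Pack $[L]^n$ with cubes of step $1$ and side $\lfloor L_1^{1/2}\rfloor$, and discard those whose image under $\pi$ meets two boxes. By the last sentence of Step 1, the discarded cubes make up a fraction $O(L_1^{-1/2})$. Each box has at most $J$ nilsequences of size $J$, for some $J\leq\exp(D^{O(1)})$. On each remaining cube, apply Proposition~\ref{prop:pack} to the nilsequences of its box, composed with $\pi$. This gives a $J^{-O(1)}$-packing of $[L]^n$. For each of its cubes $Q$, let $S_Q$ be the list of the box containing $\pi(Q)$.

Given $z\in Q$, the law of $(z,\Xi)$ is within $JL^{-1/J^{O(1)}}$ of a product law, and this is at most $\eps$ if $C$ is large. Condition the left side of~(\ref{eq:almost}) further on the cube containing $z$, and drop the non-negative contribution of the uncovered points. A fifth change of law, on each $Q$, then removes $\Xi$ from the conditioning and gives the theorem.
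\end{proof}

\section{Sites and labels}\label{sec:sites}

From now on $\bfM$ is in general position, and all constants may depend on it.

\subsection{The space of parameters}

Let $E:=\bbZ^r$. For $x\in E^k$, put
\[t(x):=\sum_lx_l,\qquad P_j(x):=\sum_l(M_j-M_l)x_l=M_jt(x)-\sum_lM_lx_l.\]
Thus the points $P_j(x)$ have the form $a+M_jt(x)$, and $P_j$ does not depend on $x_j$. When $t(x)=0$ they coincide, and we write $P(x)$ for their common value. Let
\[K:=\{x\in E^k:\ t(x)=0,\ P(x)=0\}.\]
Every $P_j$ is $K$-invariant. We will work in the groups
\[\Lambda:=E^k\times K^k,\qquad\Lambda_0:=\{(x,\kappa_1,\ldots,\kappa_k)\in\Lambda:\ t(x)=0\}.\]
Fix a basis of $K$, an identification $\Lambda_0=\bbZ^n$, and a norm on $\Lambda\otimes\bbR$. For $h\in E$, let $h^{(l)}$ be the element of $E^k$, or of $\Lambda$, with $x_l=h$ and all other entries zero.

\subsection{Sites}

\begin{dfn}[Site]
A \textbf{site} is a pair $(T,\sigma)$ with $\emptyset\neq T\subseteq[k]$ and $\min T\in\sigma\subseteq T$. Its \textbf{pivot} is $o:=\min T$. A function on $\Lambda$ \textbf{lives at} $(T,\sigma)$ if it factorizes through the homomorphism
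\[\pi_{T,\sigma}:\Lambda\to E^{[k]\setminus T}\times K^{\sigma\setminus o},\qquad(x,\kappa)\mapsto\Big(\big((x-\kappa_o)_l\big)_{l\notin T},\ (\kappa_j-\kappa_o)_{j\in\sigma\setminus o}\Big).\]
\end{dfn}

Equivalently, the function depends only on $(x_l)_{l\notin T}$ and $(\kappa_j)_{j\in\sigma}$, and is unchanged when one element of $K$ is added to $x$ and to every $\kappa_j$. For example, $P_j$ lives at $(\{j\},\{j\})$. We regard the target of $\pi_{T,\sigma}$ as a product of fewer than $k$ factors: one copy of $E$ for each $l\notin T$, and one copy of $K$ for each $j\in\sigma\setminus o$.

Order the sites by increasing $|T|$, then by decreasing $|\sigma|$, breaking ties arbitrarily. If $(T',\sigma')$ comes later than $(T,\sigma)$, then
\begin{equation}\label{eq:later}
T'\not\subseteq T\qquad\hbox{or}\qquad\sigma\setminus o\not\subseteq\sigma'.
\end{equation}
Indeed, if $T'\subseteq T$ then $T'=T$, so $o\in\sigma'$, while $\sigma\not\subseteq\sigma'$.

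Call a site \textbf{proper} if $T\neq[k]$, and let $R$ be the number of proper sites. These come first in the order. A function that lives at an improper site does not depend on $x$.

\begin{lem}\label{lem:descend}
If a function on the target of $\pi_{T,\sigma}$ ignores one of the factors, then its composition with $\pi_{T,\sigma}$ lives at a later site $(T',\sigma')$ with $T'\supseteq T$.
\end{lem}

\begin{proof}
If it ignores the copy of $K$ indexed by $j$, take $(T,\sigma\setminus j)$. If it ignores the copy of $E$ indexed by $l$, take $(T\cup\{l\},T\cup\{l\})$.
\end{proof}

The next lemma is the reason for introducing the variables $\kappa_j$.

\begin{lem}\label{lem:admissible}
Let $(T,\sigma)$ be a proper site.
\begin{itemize}
\item[(1)] There is an admissible family for $\pi_{T,\sigma}$ such that every function living at a later site is invariant under one of its members.
\item[(2)] There is an admissible family for $\pi_{T,\sigma}$, consisting of subgroups of $\Lambda_0$, such that every function living at a later site $(T',\sigma')$ with $T'\cap T\neq\emptyset$ is invariant under one of its members.
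\end{itemize}
\end{lem}

\begin{proof}
In both parts, for the factor indexed by $j\in\sigma\setminus o$ we take the subgroup that moves $\kappa_j$ alone. These subgroups lie in $\Lambda_0$, and they deal with all later sites for which $\sigma\setminus o\not\subseteq\sigma'$. By~(\ref{eq:later}), each of the remaining later sites satisfies $\sigma\setminus o\subseteq\sigma'$ and has an index $l\in T'\setminus T$.

For part (1), it now suffices to take $\{h^{(l)}:h\in E\}$ for the factor indexed by $l\notin T$.

For part (2), choose $j_0\in\sigma\setminus o$ if this set is non-empty, and otherwise put $j_0:=o$. For the factor indexed by $l\notin T$, take
\[\{h^{(l)}-h^{(j_0)}:h\in E\}\leq\Lambda_0.\]
This maps onto that factor, because $j_0\in T$. These subgroups deal with all remaining sites for which $j_0\in T'$. If $\sigma\neq\{o\}$ there are no others, since then $j_0\in\sigma'\subseteq T'$.

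We are left with the case in which $\sigma=\{o\}$ and $o\notin T'$. For each such site, adjoin $U':=\Lambda_0\cap\ker\pi_{T',\sigma'}$ to the family. We must show that its image has finite index in $E^{[k]\setminus T}$. Choose $j\in T\cap T'$ and $l\in T'\setminus T$, so that $o,j,l$ are distinct. By~(\ref{eq:gp}) there is an $\ell\in\bbN$ such that, for any $x\in E^k$, we can find $h,h'\in E$ with
\[\ell P_j(x)=(M_j-M_l)h+(M_j-M_o)h'.\]
The element
\[\kappa:=\ell x-(\ell t(x))^{(j)}-(h^{(l)}-h^{(j)})-(h'^{(o)}-h'^{(j)})\]
satisfies $t(\kappa)=0$ and $P_j(\kappa)=0$, so it lies in $K$. Consider the element of $\Lambda_0$ whose $E^k$-part is $h^{(l)}-h^{(j)}$, with $\kappa_o=-\kappa$ and all other entries zero. It lies in $U'$, because $j,l\in T'$ and $o\notin\sigma'$. Its image under $\pi_{T,\sigma}$ is $(\ell x_i)_{i\notin T}$, because $j,o\in T$. So the image of $U'$ contains $\ell E^{[k]\setminus T}$.
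\end{proof}

\subsection{The labels of a sampling scheme}\label{subs:scheme}

Fix $A\subseteq\bbZ^d$. Let $(T_i,\sigma_i)$ be the $i^{\mathrm{th}}$ site and $\pi_i$ its homomorphism. A \textbf{scheme} is a tuple $\bfS=(S_1,\ldots,S_R)$, where $S_i$ is a finite, possibly empty, list of points in the target of $\pi_i$.

A scheme determines the following process, in which bits on $\Lambda$ are stored at sites where they live. Initially, the bit $1_A\circ P_j$ is stored at $(\{j\},\{j\})$ for each $j$. Then, at stage $i=1,\ldots,R$:
\begin{itemize}
\item let $X_i$ consist of the bits now stored at the $i^{\mathrm{th}}$ site, regarded as a label on the target of $\pi_i$;
\item let $Z_i$ consist of the bits now stored at later sites, and let $Z_i^\circ$ consist of those among them whose site $(T',\sigma')$ has $T'\cap T_i\neq\emptyset$;
\item put $Y_i:=(X_i)_{S_i}$, remove $X_i$, and store each bit of $Y_i$ at the later site given by Lemma~\ref{lem:descend}, applied to the first sampled coordinate of that bit.
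\end{itemize}
The labels $X_i$ and $Z_i$ depend only on $S_1,\ldots,S_{i-1}$. Stage $i$ multiplies the total number of stored bits by at most $(|S_i|+1)^k$.

\section{Proofs of the density bounds}\label{sec:proof}

For a cube $Q\subseteq\Lambda_0$ of side $L$ and step $q$, let $\mu_Q$ be the uniform law on $Q$, and let
\[\rho(Q):=\mu_Q\{P(x)\in A\}.\]
Let $\nu_Q$ be the law of $z+(q\tau)^{(1)}$, where $z\sim\mu_Q$ and $\tau$ is independent and uniform on $[\lfloor L^{1/2}\rfloor]^r$. Thus $t(x)=q\tau$ under $\nu_Q$.

For a site with pivot $o$, the elements $\tau^{(1)}$ and $\tau^{(1)}-\tau^{(o)}$ have the same image under its homomorphism, and the second lies in $\Lambda_0$. Consequently, for large $L$,
\begin{equation}\label{eq:marginals}
\hbox{the images of $\mu_Q$ and $\nu_Q$ under each $\pi_i$ are within $L^{-1/3}$ in total variation.}
\end{equation}

\subsection{Choosing a cube and a scheme}

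\begin{prop}\label{prop:choose}
There is a $C$ such that the following holds. Let $0<\eta\leq 1/2$, and let $Q_0\subseteq\Lambda_0$ be a cube of side $N$, where $\log\log N\geq\eta^{-C}$. Then there are a cube $Q\subseteq Q_0$ of side at least $\exp(1/\eta)$ and a scheme $\bfS$ such that $\rho(Q)\geq\rho(Q_0)-\eta$ and, for all $i\leq R$,
\[\rmI_{\mu_Q}(X_i;Z_i^\circ\,|\,Y_i)\leq\eta^2\qquad\hbox{and}\qquad\rmI_{\nu_Q}(X_i;Z_i\,|\,Y_i)\leq\eta^2.\]
\end{prop}

\begin{proof}
Let $C_0$ be a large integer that serves in Theorem~\ref{thm:inverse} for all the families of Lemma~\ref{lem:admissible}. Put
\[B_1:=\lceil 6Rk\eta^{-2}\rceil,\qquad m_i:=B_i^{C_0},\qquad B_{i+1}:=B_i(4B_i^2m_i)^k,\]
and let $D:=B_{R+1}$ and $\theta:=\exp(-D^{C_0})$. Then $D\leq\eta^{-O(1)}$, and
\begin{equation}\label{eq:tail}
\sum_{i<l\leq R}B_l^{-2}B_{i+1}\leq R/B_{i+1}\leq B_i^{-3}.
\end{equation}

\emph{Step 1: an extremal choice.}\quad For a cube $Q$ and a scheme $\bfS$, let
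\[\Phi(Q,\bfS):=-\rho(Q)+\sum_{i=1}^RB_i^{-2}\Big(\rmH_Q(X_i\,|\,Y_i)+\frac{|S_i|}{B_im_i}\Big).\]
For $L\leq N$, let $\Phi^*(L)$ be the minimum of $\Phi$ over all schemes and all cubes $Q\subseteq Q_0$ of side at least $L$. Taking $Q_0$ with empty lists shows that
\[-1\leq\Phi^*(L)\leq-\rho(Q_0)+\eta\leq 1.\]
The minimum is attained. Indeed, $\Phi\leq 1$ bounds the lengths of the lists, and there are only finitely many labels on $Q_0$ with a given number of bits.

Put $N_e:=N^{\theta^e}$. The sequence $\Phi^*(N_e)$ is non-increasing, so some $e\leq 2B_R^3$ satisfies
\begin{equation}\label{eq:plateau}
\Phi^*(N_{e+1})\geq\Phi^*(N_e)-B_R^{-3}.
\end{equation}
If $C$ is large enough, then
\[\log\log N_{e+1}=\log\log N-(e+1)D^{C_0}\geq D^{C_0}.\]
Let $(Q,\bfS)$ attain $\Phi^*(N_e)$, and write $Q=z_0+q[L]^n$. Then $L\geq N_e\geq\exp(1/\eta)$, and
\[\rho(Q)\geq-\Phi(Q,\bfS)\geq\rho(Q_0)-\eta.\]

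\emph{Step 2: the labels are short.}\quad We claim that at most $B_i$ bits are stored before stage $i$, and that $|S_i|\leq 2B_i^2m_i$. The first assertion holds for $i=1$. Suppose it holds for $i$. If $S_i,\ldots,S_R$ were emptied, then the terms of $\Phi$ with index less than $i$ would be unchanged, and by~(\ref{eq:tail}) the others would total at most $2/B_i$. So minimality gives $|S_i|\leq 2B_i^2m_i$.

It follows that at most $B_{i+1}$ bits are stored after stage $i$, which completes the induction. By the choice of $B_{i+1}$, this remains true if $m_i$ further points are appended to $S_i$.

\vspace{7pt}

\emph{Step 3: conditional independence.}\quad Fix $i$, and let $h$ be either of the entropies
\[\rmH_{\mu_Q}(X_i\,|\,Y_i,Z_i^\circ),\qquad\rmH_{\nu_Q}(X_i\,|\,Y_i,Z_i).\]
Pull all labels back by $y\mapsto z_0+qy$ on $\Lambda$, and by $p\mapsto\pi_iz_0+qp$ on the target of $\pi_i$. This preserves invariance under subgroups and commutes with sampling. The two laws become those of $y=z$ and $y=z+\tau^{(1)}$, with $z$ uniform on $[L]^n$.

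In the first case, hypothesis (a) of Theorem~\ref{thm:inverse} holds for all translations in $\Lambda_0$, and we use the family from Lemma~\ref{lem:admissible}(2). In the second case, it holds for all translations in $\Lambda=\Lambda_0\oplus E^{(1)}$, and we use the family from Lemma~\ref{lem:admissible}(1). Hypothesis (b) is trivial in the first case and is~(\ref{eq:marginals}) in the second.

Apply that theorem with $X=X_i$, $Y=Y_i$ and $B=B_i$. It gives a $\theta$-packing of $Q$ by cubes $Q'$, with lists $S_{Q'}$ of length at most $m_i$. Let $\bfS_{Q'}$ be the scheme
\[(S_1,\ldots,S_{i-1},\,S_iS_{Q'},\,\emptyset,\ldots,\emptyset).\]
We average $\Phi(Q',\bfS_{Q'})$ with the weights $|Q'|/|Q|$, whose sum lies between $1-L^{-\theta}$ and $1$.
\begin{itemize}
\item The average of $-\rho(Q')$ is at most $-\rho(Q)+L^{-\theta}$.
\item For $l<i$, the labels $X_l$ and $Y_l$ are unchanged. Since conditioning on $Q'$ cannot increase entropy, these terms do not increase on average.
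\item By~(\ref{eq:concat}) and Theorem~\ref{thm:inverse}, the $i^{\mathrm{th}}$ entropy has average at most $h+1/B_i$. The quantity $|S_i|/(B_im_i)$ increases by at most $1/B_i$.
\item By Step 2 and~(\ref{eq:tail}), the terms with $l>i$ total at most $B_i^{-3}$.
\end{itemize}
So the average is at most
\[\Phi(Q,\bfS)-B_i^{-2}\big(\rmH_Q(X_i\,|\,Y_i)-h\big)+3B_i^{-3}+L^{-\theta}.\]
On the other hand, every $Q'$ has side at least $L^\theta\geq N_{e+1}$. By~(\ref{eq:plateau}), the average is therefore at least $\Phi(Q,\bfS)-B_R^{-3}-L^{-\theta}$. Since $2L^{-\theta}\leq B_R^{-3}$, we obtain
\[\rmH_Q(X_i\,|\,Y_i)-h\leq 5/B_i.\]
In the first case, the left side is the required mutual information. In the second, it differs from the required mutual information by at most $3DL^{-1/6}\leq 1/B_i$, by~(\ref{eq:marginals}) and Lemma~\ref{lem:cty}. Finally, $6/B_i\leq\eta^2$.
\end{proof}

\subsection{Proof of Theorem B}

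Let $A\subseteq[N]^d$ have density at least $\alpha$, and let $Q_0:=[N]^n\subseteq\Lambda_0$. On $Q_0$ we have $|P(x)|=O(N)$. By averaging over the translates of $A$ by vectors of size $O(N)$, we may replace $A$ by a translate for which $\rho(Q_0)\geq 4\beta$, where $\beta:=c\alpha$ for a sufficiently small constant $c>0$. Put
\[\eta:=\beta^{2^R}/(2R).\]
This is at least $\alpha^{O(1)}$, so Proposition~\ref{prop:choose} applies if the constant in Theorem B is large enough. Let $Q$ and $\bfS$ be the resulting cube and scheme, let $L$ be the side of $Q$, and write $\mu:=\mu_Q$ and $\nu:=\nu_Q$.

\vspace{7pt}

\emph{Step 1: the replacements.}\quad Let $\zeta_1,\ldots,\zeta_R$ be uniform on $[0,1]$, independent of each other and of everything else. Choose functions $\chi_i$ so that, for each value of $Y_i$, the variable
\[\tilde X_i:=\chi_i(Y_i,\zeta_i)\]
has the conditional law of $X_i$ under $\mu$ given that value. On values of $\mu$-probability zero, define $\chi_i$ arbitrarily.

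We define $\{0,1\}$-valued expressions $\phi_{i,j}$ for $1\leq i\leq R+1$ and $j\in[k]$. Let $\phi_{1,j}:=1_A\circ P_j$, and obtain $\phi_{i+1,j}$ from $\phi_{i,j}$ by substituting $\tilde X_i$ for $X_i$. By induction, $\phi_{i,j}$ is a function of
\begin{itemize}
\item $\zeta_1,\ldots,\zeta_{i-1}$, and
\item the bits that are stored, just before stage $i$, at sites $(T,\sigma)$ with $j\in T$.
\end{itemize}
(For $i=R+1$ this means at the end of the process.) Indeed, $X_i$ can occur in $\phi_{i,j}$ only if $j\in T_i$, and the bits of $Y_i$ are stored at sites with $T\supseteq T_i$. Let
\[a_i:=\Ex_\mu\prod_{j=1}^k\phi_{i,j},\qquad b_i:=\Ex_\nu\prod_{j=1}^k\phi_{i,j},\]
where the expectations include the variables $\zeta_l$.

We have $a_1=\rho(Q)\geq 2\beta$, and $b_1$ is the probability under $\nu$ that all the points $P_j(x)$ lie in $A$. At the end of the process every bit is stored at an improper site, so it depends only on $(\kappa_1,\ldots,\kappa_k)$. That tuple has the same law under $\mu$ and $\nu$. Hence
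\begin{equation}\label{eq:end}
a_{R+1}=b_{R+1}.
\end{equation}

\emph{Step 2: the effect under $\nu$.}\quad If $\tilde X_i$ were drawn using conditional laws under $\nu$, then~(\ref{eq:pinsker}) would show that $(X_i,Y_i,Z_i)$ and $(\tilde X_i,Y_i,Z_i)$ are within $\eta$ in law under $\nu$. By~(\ref{eq:marginals}), using conditional laws under $\mu$ instead costs at most a further $2L^{-1/3}\leq\eta$. Both triples are independent of $\zeta_1,\ldots,\zeta_{i-1}$, so
\begin{equation}\label{eq:nu}
|b_{i+1}-b_i|\leq 2\eta.
\end{equation}

\emph{Step 3: the effect under $\mu$.}\quad Fix $\zeta_1,\ldots,\zeta_{i-1}$, and put
\[W:=(Y_i,Z_i^\circ),\qquad f:=\prod_{j\in T_i}\phi_{i,j},\qquad f':=\prod_{j\notin T_i}\phi_{i,j}.\]
Then $f$ is a function of $(X_i,W)$, while $f'$ is unaffected by the substitution. Let $\tilde f(W)$ be the average of $f(\tilde X_i,W)$ over $\zeta_i$. Proposition~\ref{prop:choose} and~(\ref{eq:pinsker}) give
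\[\Ex_\mu\big|\tilde f-\Ex_\mu(f\,|\,W)\big|\leq\eta.\]
Since $f\geq ff'$ and $f'\geq ff'$, it follows that
\[\Ex_\mu(\tilde ff')+\eta\ \geq\ \Ex_\mu\big[\Ex_\mu(f\,|\,W)\,\Ex_\mu(f'\,|\,W)\big]\ \geq\ \Ex_\mu\big[\Ex_\mu(ff'\,|\,W)^2\big]\ \geq\ \big(\Ex_\mu(ff')\big)^2.\]
Averaging over $\zeta_1,\ldots,\zeta_{i-1}$ and using convexity once more gives
\begin{equation}\label{eq:mu}
a_{i+1}\geq a_i^2-\eta.
\end{equation}

\emph{Step 4: conclusion.}\quad By~(\ref{eq:mu}) and induction, $a_i\geq 2\beta^{2^{i-1}}$ for all $i\leq R+1$. Together with~(\ref{eq:end}) and~(\ref{eq:nu}), this yields
\[b_1\geq 2\beta^{2^R}-2R\eta=\beta^{2^R}.\]
Under $\nu$ we have $t(x)=q\tau\in\bbN^r$. Since the $M_j$ are distinct, the probability that two of the points $P_j(x)$ coincide is at most $k^2/\lfloor L^{1/2}\rfloor$. This is less than $\beta^{2^R}$, because $L\geq\exp(1/\eta)$ and $c$ is small. So with positive probability the points $P_1(x),\ldots,P_k(x)$ are distinct and all lie in $A$, and then they form a copy of $\bfM$. This proves Theorem B, and with it Theorem A and Corollary A$'$. \qed

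\section{Further questions}\label{sec:ques}

\subsection{Patterns not in general position}

If~(\ref{eq:gp}) fails, then some non-zero linear form takes the same value at three points of every copy. Such a form is $K$-invariant, so the variables $\kappa_j$ cannot conceal it, and relations like~(\ref{eq:zero-sum}) survive. For the corner in $\bbZ^3$, the group $K$ is trivial.

\begin{ques}
Does the bound of Theorem B hold for the patterns of Example~\ref{ex:non}, or for every tuple $\bfM$?
\end{ques}

\subsection{Stronger bounds for squares}

Our labels have $\alpha^{-O(1)}$ bits, and Proposition~\ref{prop:choose} may pass to a smaller cube $\alpha^{-O(1)}$ times. Both features would have to change in order to approach the bounds that are known for corners and progressions~\cite{JLLOS,OAI}.

\begin{ques}
Does every subset of $[N]^2$ without an axis-parallel square have density $O(\exp(-(\log N)^c))$ for some $c>0$?
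\end{ques}

\end{document}
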